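\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}

\newcommand\R{\mathbf{R}}
\newcommand\Z{\mathbf{Z}}
\newcommand\cG{\mathcal{G}}
\DeclareMathOperator\Sim{Sim}

\newcommand\thmmain{There exists a closed orientable hyperbolic $3$-manifold with a Lorentzian similarity structure.}
\newcommand\corconf{There exists a closed orientable hyperbolic $3$-manifold with a conformally flat Lorentzian metric.}

\title{Hyperbolic manifolds with a Lorentzian similarity structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
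We construct closed hyperbolic $3$-manifolds that carry a conformally flat Lorentzian metric. They have a \emph{Lorentzian similarity structure}: an atlas in Minkowski space whose changes of charts are composed of isometries and homotheties.

Such examples cannot exist with isometries alone, by a theorem of Carri\`ere, nor in Euclidean signature, by a theorem of Fried. Some of our gluing maps resemble the dynamics that the proofs of these theorems study.
\end{abstract}

\section{Introduction}

This paper deals with closed manifolds modelled on the similarities of Minkowski space. We write the Lorentzian form of $\R^3$ in a basis of null vectors,
\begin{equation}
Q(x)=x_1x_2+x_2x_3+x_3x_1,
\end{equation}
and we let $\Sim(Q)$ be the group of affine maps whose linear part multiplies $Q$ by a positive constant. A \emph{Lorentzian similarity structure} is a $(\Sim(Q),\R^3)$-structure.

Two neighbouring geometries are very rigid. Fried~\cite{Fried} proved that a closed Euclidean similarity manifold is finitely covered by a torus or by a Hopf manifold. Carri\`ere~\cite{Carriere} proved that a closed flat Lorentzian manifold is complete, and in dimension three its fundamental group is then virtually solvable~\cite{FG}.

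Alexandre~\cite{Alexandre} isolated the idea behind both proofs and named it a \emph{Fried dynamics}. An incomplete geodesic of a closed manifold is recurrent. The holonomy of its returns contracts some directions and expands others, and the set of invisible points is ruled by the expanded ones. He used this to treat the affine geometries whose linear part is a diagonal one-parameter group, up to rotations.

\vskip10pt
Lorentzian similarities contain two commuting one-parameter groups, boosts and homotheties. Together they can expand a null line while contracting transversally to it. We show that this destroys all rigidity.

\begin{theorem*}[\ref{thm-main}]
\thmmain
\end{theorem*}

\paragraph{Conformally flat Lorentzian manifolds}
Every closed $3$-manifold has Lorentzian metrics, and it is an open problem to decide which ones have a conformally flat one. Metrics of constant curvature only give virtually solvable groups and Seifert manifolds~\cite{Carriere,FG,Klingler,KR}. Frances~\cite{Frances} obtained further examples from Schottky groups acting on the Einstein universe, by gluing complements of lightlike geodesics along tori. To our knowledge no closed hyperbolic example was known. We settle this case.

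\begin{corollary*}[\ref{cor-conf}]
\corconf
\end{corollary*}

\paragraph{Affine manifolds}
Our structures are in particular affine. They are therefore also incompatible with the conjecture, recorded in~\cite{Choi}, that closed hyperbolic $3$-manifolds are never affine, and with the vanishing of simplicial volume conjectured in~\cite{BCL}. Most of the work below, however, comes from requiring the holonomy to preserve a light cone.

\paragraph{Origin of the methods}
Some of our gluing maps expand one direction and contract the others, like the returns of a Fried dynamics in~\cite{Alexandre}. Matching pieces through a system of linear gluing equations goes back to Haken. Completed universal covers of branch locus complements have been studied by Gromov and by Panov and Petrunin. We use standard facts on CAT(0) spaces and cube complexes~\cite{BH,Sageev}, a theorem of Bridson~\cite{Bridson}, and geometrization~\cite{BBBMP}.

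\paragraph{Organization of the paper}
Section~\ref{sec-2} defines roses and pieces, and explains how pieces are glued. Section~\ref{sec-3} constructs the pieces. Section~\ref{sec-4} proves that the resulting manifold is hyperbolic.

\section{Roses}\label{sec-2}

Indices $a\in\{1,2,3\}$ are read modulo $3$. For $s\in\{\pm1\}^3$ we set $Q_s(x)=Q(s_1x_1,s_2x_2,s_3x_3)$, with polar form $\langle x,y\rangle=Q_s(x+y)-Q_s(x)-Q_s(y)$.

\begin{definition}
A \emph{cone manifold} is a closed $3$-manifold with a translation structure outside finitely many disjoint straight circles, called \emph{singular}. Near a singular circle it is the product of a circle and a flat cone of angle $4\pi$.

A \emph{rose} is an embedded graph with one vertex, whose edges are straight loops in three independent directions. One direction has a single edge, the \emph{stem}. The other edges are the \emph{petals}, and their interiors avoid the singular circles. Either the stem is nonsingular and there is one petal in each other direction, or the stem is a singular circle and there are two. In the second case the rose is \emph{branched}.
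\end{definition}

\paragraph{Standard neighbourhoods}
Let $T=(\R/4\Z)^3$, $J=[-1,1]$ and $O=[1,3]$. Let $K\subset T$ be the set of points with at least two coordinates in $J$, and $K^*$ the set of points with at least two coordinates in $O$. These are handlebodies with the same boundary. Let
\begin{equation}
B=\big[(0.92,\,0),(1.5,\,1.4)\big]\times\R/4\Z .
\end{equation}
This annulus has one boundary circle inside $K$ and the other inside $K^*$.

Let $Y$ be either $T$, or the double branched cover obtained by cross-gluing two sheets $m=0,1$ along $B$. By stretching the slabs $2.2\le x_a\le 2.3$, give the sheet $m$ a period $\lambda_{a,m}$ in the direction $a$, with $\lambda_{3,0}=\lambda_{3,1}$.

\begin{definition}
A \emph{type} $\tau$ consists of one of the two choices for $Y$, the lengths $\lambda_{a,m}$, and a form $Q_s$. We denote by $H_\tau$ the part of $Y$ over $K$.
\end{definition}

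Thus $H_\tau$ is a regular neighbourhood of the rose over the three coordinate circles through $(0.92,0,0)$. The edges of this rose have lengths $\lambda_{a,m}$. Stretching $O$ in another way, with the same periods, gives the same $H_\tau$.

A basis $(f_1,f_2,f_3)$ of null vectors is \emph{balanced} if $|\langle f_i,f_j\rangle|$ is the same for all $i\ne j$. In such a basis, $Q_s$ is a positive multiple of some $Q_{s'}$. If the edges of a rose have the directions $f_i$, its \emph{thickening} is the neighbourhood swept by the vectors $\sum x_if_i$ with $|x_i|\le3$.

\begin{lemma}\label{lem-type}
Let $R$ be a rose directed by a balanced basis, with $f_3$ along the stem. Assume that its thickening is embedded and meets no singular circle other than the stem. Then a neighbourhood of $H_\tau$ embeds in the thickening by a similarity, for a type $\tau$ whose lengths are those of the edges of $R$ in this basis.
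\end{lemma}

\begin{proof}
The thickening consists of a box at the vertex and a product tube along each edge. In the unbranched case it is determined by the lengths.

In the branched case, the two outgoing rays in the direction $f_1$ can be joined to the two incoming rays in two ways. They are distinguished by the side, $+f_2$ or $-f_2$, on which a parallel copy of a petal closes up after one turn. The same holds for the direction $f_2$. After changing the signs of $f_1$ and $f_2$, both sides are the negative ones, as in $H_\tau$.
\end{proof}

\begin{definition}
Consider a cone manifold with a form $Q_s$. An \emph{output} of type $\tau$ is a copy of $H_\tau$ embedded by a similarity. An \emph{input} of type $\tau$ is a copy of the part of $Y$ over $K^*$, embedded by a similarity together with a neighbourhood. A \emph{piece} is what remains after removing the interiors of finitely many disjoint inputs and outputs which contain all the singular circles.
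\end{definition}

A piece lies on the outer side of $\partial H_\tau$ at an output, and on the inner side at an input. Gluing an input boundary to an output boundary of the same type therefore gives a similarity structure.

Given integers $L\le\Lambda$, a type is \emph{admissible} if its lengths are integers in $[L,\Lambda]$. There are finitely many admissible types. The next section proves the following.

\begin{proposition}\label{prop-pieces}
There are integers $n,L,\Lambda$ and the following pieces, all of whose outputs are admissible.
\begin{itemize}
\item For each admissible $\tau$, a piece $P_\tau$ with $n^3$ inputs, all of type $\tau$, and fewer than $n^3$ outputs.
\item A nonempty piece $P_\emptyset$ without inputs.
\end{itemize}
\end{proposition}

\begin{corollary}\label{cor-glue}
Finitely many copies of these pieces can be glued into a closed manifold with a Lorentzian similarity structure.
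\end{corollary}

\begin{proof}
Let $E_{\tau'\tau}$ and $b_{\tau'}$ be the numbers of outputs of type $\tau'$ in $P_\tau$ and in $P_\emptyset$. The column sums of $E$ are less than $n^3$. Hence
\begin{equation}
k=(n^3-E)^{-1}b=\sum_{j\ge0}n^{-3j-3}E^jb
\end{equation}
is rational and nonnegative. Let $d$ be a common denominator. Take $d$ copies of $P_\emptyset$ and $dk_\tau$ copies of $P_\tau$. Since $n^3k=Ek+b$, each type has as many inputs as outputs, and we glue them in pairs. Changing the signs of the coordinates in each piece turns its form $Q_s$ into $Q$.
\end{proof}

\section{Construction of the pieces}\label{sec-3}

\paragraph{Idea of the proof of proposition~\ref{prop-pieces}}
A singular null circle cannot be removed locally. We enclose it in $H_\tau$, and replace $H_\tau$ by a piece whose own singular circles are enclosed in turn, in thinner outputs. In the universal cover this never ends, and the singular lines become invisible lines.

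To close up we need fewer outputs than inputs. We achieve this by making each new singular circle very long. A boost along the circle, composed with a homothety, then brings its length back into $[L,\Lambda]$. These maps resemble the returns of a Fried dynamics.

\subsection*{A branched cover}

We describe the construction for a branched type. For an unbranched type, omit $B$ and the label $m$ everywhere.

The \emph{walls} of $T$ are the annulus $B$ and, for each $a$,
\begin{equation}
\begin{gathered}
S_a=\{x_{a+1}=-0.7,\ |x_{a+2}|\le0.98\},\\
A_a=\{x_a=2,\ |x_{a+2}|\le1.2\},\qquad C_a=\{x_a=2.2\}.
\end{gathered}
\end{equation}
In each direction $a$, choose finitely many coordinate circles, the \emph{rods}. We require their coordinates $(x_{a+1},x_{a+2})$ to lie in $(-0.9,0.9)\times(-0.98,0.98)$ and to meet every square of side $0.01$ in this rectangle. We choose them generically.

The \emph{base circles} are the rods and the boundary circles of the walls. They are pairwise disjoint; let $r$ be their number. Those contained in $K$ are \emph{inner}: the rods, the circles of $\partial S_a$, and one circle of $\partial B$. The others are \emph{outer}. Fix a multiple $n$ of $12$ with $n>64r$.

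We take $N=64n^3$ sheets, labelled by
\begin{equation}
(u,v,m,c)\in(\Z/2)^3\times\{0,1,2,3\}\times\Z/2\times(\Z/n)^3 .
\end{equation}
We identify the values $1,2,3$ of $v$ with the directions; the value $0$ is not a direction. The sheets are glued along the walls by the following rules.
\begin{itemize}
\item Crossing $S_a$ changes $u_a$.
\item Crossing $A_a$ exchanges $v=0$ and $v=a$ if $u_{a-1}=1$.
\item Crossing $B$ changes $m$ if $u_1=u_3=0$ and $v\in\{0,3\}$.
\item Crossing $C_a$ positively adds $\kappa_a$ to $c_a$. Here $\kappa_a=0$ if $u_{a+1}=u_{a+2}=0$ and $v\ne a$, and $\kappa_a=1$ otherwise.
\end{itemize}
The pairs of walls that meet are
\begin{equation*}
(S_a,S_b),\ (S_a,A_a),\ (B,S_2),\ (B,A_3),\ (C_a,S_a),\ (C_a,A_{a-1}),\ (C_3,B),\ (C_a,C_b).
\end{equation*}
In each case the two permutations commute. We thus obtain a branched cover $\pi\colon X\to T$, which is a cone manifold. It need not be connected.

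The \emph{collar sheets} are those with $u=0$ and $v=0$. The walls $A_a$ and $C_a$ act trivially on them, and $S_a$ lies in the interior of $K$. Hence, for each value of $c$, the collar sheets over $K^*$ form a copy of the part of $Y$ over $K^*$, and the same holds for a neighbourhood. These are the $n^3$ inputs.

The stems of the outputs will be all the lifts of the rods and all the singular circles outside the inputs. A stem of direction $a$ is of one of three kinds.
\begin{enumerate}
\item[(I)] It is inner. It crosses $S_{a-1}$, $A_a$, $C_a$, and possibly $B$ if $a\ne3$. If $v\notin\{0,a\}$, then $v$ is constant and $u_{a-1}$ alternates. Otherwise, at its successive crossings of $C_a$, the pair $(u_{a-1},v)$ runs through the cycle
\begin{equation}\label{eq-cycle}
(0,0),\ (1,a),\ (0,a),\ (1,0).
\end{equation}
\item[(II)] It lies over $\partial A_{a+2}$, with $u_{a+1}=1$ and $v\in\{0,a+2\}$. It crosses only $C_a$ and possibly $B$.
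\item[(III)] It lies over the outer circle of $\partial B$, with $u_1=u_3=0$, $v\in\{0,3\}$ and $(u_2,v)\ne(0,0)$. It crosses only $C_3$.
\end{enumerate}

\begin{lemma}\label{lem-count}
There are fewer than $n^3$ stems.
\end{lemma}

\begin{proof}
By the list above, each stem crosses $C_a$ with $\kappa_a=1$ at least once. If $(u,v,m)$ first returns after $d$ turns, then $c_a$ has increased by an integer between $1$ and $d$. So the stem makes at least $n$ turns before closing. There are therefore at most $rN/n=64rn^2$ stems.
\end{proof}

\paragraph{General position}
Surround the base circles by disjoint thin square \emph{tubes}. We take them thin enough that the following ranges are disjoint: the ranges of a coordinate on two tubes, unless the two circles have the same value of that coordinate; and, for each sign, the ranges of $x_{a+1}\pm x_{a+2}$ on the inner tubes of direction $a$.

A component of the preimage of a tube is the product of a circle with a square, or with a double cover of a square. We may move its centre inside the square, dragging the adjacent wall, without changing anything outside. We keep the notation $\pi\colon X\to T$ for the result.

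In this way we make each stem $\ell$ of direction $a$ lie over the coordinate circle through a point $p_\ell$, whose coordinate $x_a$ we choose in $(1.6,1.8)$. We also choose a point $p^*\in O^3$ such that each input is a regular neighbourhood of a rose lying over the coordinate circles through $p^*$. We arrange that all the coordinates of all these points, together with $1$, are linearly independent over $\mathbf Q$.

Fix $\delta\in(0,1)$ smaller than the distance to $\frac1{10}\Z$ of every signed sum of between one and four of these coordinates.

\paragraph{Constants}
The same constants will serve for the branched and the unbranched construction. Choose an integer $\rho\ge100/\delta$ and set $\Theta=\rho N^2$. Next choose large positive integers $q,q'$ such that
\begin{equation}\label{eq-pell}
q(q-1)=2q'(q'-1),\qquad q\equiv q'\equiv1 \pmod n .
\end{equation}
The equation reads $(2q-1)^2-2(2q'-1)^2=-1$. Its solutions come from the odd powers of $1+\sqrt2$, which are periodic modulo $2n$, so arbitrarily large choices exist. Set $w=q-q'$ and $\nu=q'(q'-1)$. We have $q/q'\to\sqrt2$, and we assume $w^2,\nu\ge\Theta$.

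Then choose a large multiple $L$ of $\Theta$, and set
\begin{equation}
\Lambda_0=\rho Nw^2\nu L,\qquad\Lambda=\rho N\Lambda_0 .
\end{equation}
How large $q$ and then $L$ must be is specified in lemmas~\ref{lem-tilted} and~\ref{lem-tiltedinc}. An admissible type is \emph{small} if its lengths are at most $\Lambda_0$.

\paragraph{Stretching}
Fix an admissible type $\tau$. Let $\mu_{a,m}\in[L,L+\Theta)$ be the integer such that $\Theta$ divides $\lambda_{a,m}+\mu_{a,m}$. Multiply all lengths in $O$ by $\rho$. Then lengthen each component of the preimage of the slab $2.2\le x_a\le2.3$, so that the period in the direction $a$ becomes
\begin{equation}\label{eq-periods}
\begin{cases}
\lambda_{a,m}&\text{if } v=0,\ u_{a+1}=u_{a+2}=0,\\
\mu_{a,m}&\text{if } v=0,\ u_{a+1}=0,\ u_{a+2}=1,\\
\nu L&\text{if } v=a,\\
L&\text{otherwise.}
\end{cases}
\end{equation}
This is well defined, because the walls that cross $C_a$ preserve the period. We give $X$ the form $Q_s$ of $\tau$. The inputs now have type $\tau$.

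The periods on the first line are called \emph{long}. All the others are at most $\nu L$. A stem is \emph{long} if it meets a long period. By the list above, the long stems are those of kind (I) with $u_{a+1}=0$ and $v\in\{0,a\}$.

The complement of the lengthened slab in a coordinate circle is its \emph{core}. Its length does not depend on $L$.

\subsection*{Upright roses}

Choose a vertex on each stem $\ell$, over $p_\ell$. If $\ell$ is inner with $v\in\{0,a\}$, choose it in a sheet with $v=a$. From this vertex, follow the lifts of the two other coordinate circles through $p_\ell$ until they return to the vertex.

\begin{lemma}\label{lem-upright}
This defines disjoint roses, called \emph{upright}. Their petals and their outer stems avoid the collar sheets. Each edge makes at most $N$ turns. A petal of an inner stem meets no long period. A petal of an outer stem that meets a long period makes only one turn.
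\end{lemma}

\begin{proof}
Different roses lie over disjoint graphs of $T$, since the points $p_\ell$ and $p^*$ have distinct coordinates. An edge passes over $p_\ell$ at most once in each sheet.

Let $\ell$ have direction $a$. Its petals lie over a torus $x_a=\text{const}$. This torus meets only $S_a$, $A_{a+2}$, $C_{a+1}$, $C_{a+2}$, and $B$ if $a=3$. So the petals change only $u_a$, $v$, $c_{a+1}$, $c_{a+2}$, and $m$ if $a=3$. The stem changes only $u_{a-1}$, $v$, $c_a$, and $m$ if $a\ne3$. They do not both change $v$: when the stem does, the petals stay in $v=a$. Hence the petals meet the stem only at the vertex.

No wall meets both petal circles of $T$, except the wall bounded by $\ell$. For $B$, this holds because the other stems of direction $3$ have $x_1<0.91$ or $x_2>1.9$. So two petals of different directions can only meet over $p_\ell$, in a sheet that differs from that of the vertex at most by crossing the wall bounded by $\ell$. Such a point is the vertex. We therefore have a rose.

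Suppose $\ell$ is inner. Then $v\ne0$ at the vertex. The petals of direction $a+1$ keep $v$ constant. Those of direction $a+2$ can reach $v=0$ only when $u_{a+1}=1$. So they all avoid the long periods and the collar sheets.

Suppose $\ell$ is outer. The conditions in (II) and (III) persist along the petals and exclude the collar sheets. In case (II), the petals of direction $a+2$ have $u_{a+1}=1$ and meet no long period. Any other petal, of direction $b$, meets only $C_b$ and the wall bounded by $\ell$. So along it $u$ is constant and $v\ne b$. If it meets a long period, then $\kappa_b=0$ all along it, and it is back at the vertex after one turn.
\end{proof}

We use the balanced basis $(e_i/\rho)$ for inner stems and $(e_i)$ for outer stems. Distinct coordinates of the points $p_\ell,p^*$ differ by at least $\delta$ in $J$, and by at least $\rho\delta\ge100$ in the stretched $O$. They are also that far from the endpoints of these intervals. So the thickenings are embedded, pairwise disjoint, and disjoint from the inputs.

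The lengths in these bases are integers, at least $L$. By lemma~\ref{lem-upright} they are at most $\Lambda$, except possibly for the long stems. If $\tau$ is small, a long stem has length at most $\rho N\Lambda_0=\Lambda$. Lemma~\ref{lem-type} then gives all the outputs of $P_\tau$.

For $P_\emptyset$, take $X=T$ with the rods and no walls. Stretch it in the same way to period $L$, and use the upright roses of the rods.

\subsection*{Tilted roses}

Assume now that $\tau$ is not small. We discard the upright petals of the long stems, and replace them as follows.

Let $\ell$ be a long stem of direction $a$. Write $(x,y,t)=(x_{a+1},x_{a+2},x_a)$ for the stretched coordinates, and call the direction $t$ vertical. The vector
\begin{equation}
f(q)=\big(s_xq,\ s_y(1-q),\ s_tq(q-1)\big)
\end{equation}
is null. With $e=(0,0,s_t)$ we have $\langle f(q),e\rangle=1$ and $\langle f(q),f(q')\rangle=w^2$. Hence
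\begin{equation}\label{eq-frame}
\Big(\frac{\Theta}{w^2}f(q),\ \frac{\Theta}{w^2}f(q'),\ \Theta e\Big)
\end{equation}
is balanced. The horizontal components of this basis tend to $0$ as $q\to\infty$.

By~\eqref{eq-periods}, the sheets with $v=a$ map by translations to the torus
\begin{equation}
T_a=\R^3/(L\Z\times L\Z\times\nu L\Z).
\end{equation}
We place the origin of $T_a$ at the point where the original coordinates vanish. Before choosing $L$, fix irrational numbers $\zeta_\ell\in(\nu/3,2\nu/3)$ with irrational differences. Put the vertex on $\ell$ at height $\zeta_\ell L$, in a sheet with $v=a$ and $u_{a-1}=1$. Follow the straight lines from this vertex in the directions $f(q)$ and $f(q')$.

\begin{lemma}\label{lem-tilted}
If $q$ and then $L$ are large enough, this defines roses, called \emph{tilted}. Their thickenings for the basis~\eqref{eq-frame} are embedded. They are disjoint from one another, from the other thickenings and from the inputs. Their types are admissible and small.
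\end{lemma}

\begin{proof}
\emph{Step 1: away from the vertex.}
By~\eqref{eq-pell}, the vectors $Lf(q)$ and $Lf(q')$ are primitive in the lattice of $T_a$. They define two closed geodesics, which make respectively two and one vertical turns. The values of $s_xx+s_yy$ and of $t$ show that they meet each other, and the vertical line through the vertex, only at the vertex.

Rescale $T_a$ by $1/L$ and let $L\to\infty$. The cores shrink to points. All vertical edges tend to the axis $x=y=0$. All horizontal edges, and the walls $A_a$, $S_{a+1}$, $S_{a+2}$, tend into $\{t=0,\ xy=0\}$. So does $B$ if $a\ne3$.

Since $\zeta_\ell$ is irrational, our geodesics avoid this last set. Since the differences of the $\zeta_\ell$ are irrational, they avoid the geodesics of the other tilted roses. The thickenings have a width independent of $L$. So for large $L$, the only possible collisions are with vertical edges, during the single passage of each turn through the square where $x$ and $y$ are in the core.

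In particular, the petals stay in the sheets with $v=a$ and $u_{a-1}=1$. They cross only $S_a$, the walls $C_b$, and $B$ if $a=3$.

\emph{Step 2: near the vertex.}
In that square, $s_xx+s_yy$ varies by $O(1/q)$ along a petal and its thickening. On any other inner stem, its value differs from that on $\ell$ by at least $\delta$. On any other vertical edge it differs by at least $\rho\delta-4$. The upright thickenings spread these values by at most $6/\rho$ and $6$ respectively. So there is no collision for large $q$. The thickening of $\ell$ itself has horizontal width $O(1/q)$, and stays away from all other edges.

For large $q$, the petals also avoid the tubes of the singular vertical base circles other than that of $\ell$. Finally, we have $x\pm y\ge0.8$ on $B$ and $x\pm y\le0.3$ on $\partial S_3$. So if $\ell$ lies over $\partial S_3$, its petals do not cross $B$.

\emph{Step 3: closing up.}
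On the petals, $\kappa_{a+1}=\kappa_a=1$. The value of $\kappa_{a+2}$ is constant between two passages through the square. Since $q\equiv q'\equiv1\pmod n$, one turn leaves $c_{a+2}$ unchanged. It adds $(s_x,2s_t)$ to $(c_{a+1},c_a)$ for the direction $f(q)$, and $(s_x,s_t)$ for the direction $f(q')$.

These two vectors form a basis of $(\Z/n)^2$, and $c_{a+1}$ is constant on $\ell$. So a petal can meet $\ell$, or a petal of the other direction, only after a multiple of $n$ turns.

We claim that after $n$ turns it is back at the vertex. Only $u_a$ and $m$ remain to be checked.
\begin{itemize}
\item If $\ell$ is nonsingular, every turn acts on $(u_a,m)$ by the same permutation. Its order divides $12$, hence $n$.
\item If $\ell$ lies over $\partial S_a$, then $m$ is constant, and both values of $u_a$ give the vertex.
\item If $\ell$ lies over $\partial B$, then $u_3$ changes at every turn or never, and both values of $m$ give the vertex.
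\end{itemize}
So we have a rose. Its thickening lifts the embedded thickening of its image, and is embedded.

\emph{Step 4: lengths.}
In the basis~\eqref{eq-frame}, the petals have length $nLw^2/\Theta$. This is an integer in $[L,\Lambda_0]$.

Along the cycle~\eqref{eq-cycle}, the stem meets the periods $\lambda_{a,m}$, $\nu L$, $\nu L$ and $\mu_{a,m}$. The label $m$ is the same in the first and the last, because $B$ acts trivially in between. So $\Theta$ divides the length of $\ell$. This length lies between $\nu L$ and $N\Lambda$. After division by $\Theta$ we get an integer between $L$ and $N\Lambda/\Theta=\Lambda_0$.
\end{proof}

Lemmas~\ref{lem-type} and~\ref{lem-count} now complete the proof of proposition~\ref{prop-pieces}. We record two properties for later use: \emph{tilted outputs have small type, and a piece $P_\tau$ with $\tau$ small has no tilted output}.

\paragraph{Note}
Compared with the coordinate basis, the basis~\eqref{eq-frame} is scaled by $\Theta$ along $e$, by $\Theta/w$ on $e^\perp/e$, and by $\Theta/w^2$ on $\R^3/e^\perp$. In the language of~\cite{Alexandre}, the stem is the expanded direction and both transverse directions are contracted.

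\section{Hyperbolicity}\label{sec-4}

Let $X$ be a cone manifold. Let $\cG\subset X$ be a finite disjoint union of roses and straight circles, such that each singular circle lies in $\cG$ or avoids it. Let $Z$ be the metric completion of the universal cover of a component of $X-\cG$, and let $\widetilde\cG\subset Z$ be the added set. We use the word \emph{vertex} for the points over the vertices of the roses.

\begin{lemma}\label{lem-cat}
The space $Z$ is a CAT(0) polyhedral complex with finitely many shapes. The local fundamental groups of $X-\cG$ at the points of $\cG$ inject.

Let $F\subset Z$ be isometric to an open convex subset of the Euclidean plane. Then $F$ contains no vertex. If $F$ meets an edge of $\widetilde\cG$ at a point, it contains a neighbourhood of that point in the edge.
\end{lemma}

\begin{proof}
Subdivide $X$ into convex cells so that $\cG$ is a subcomplex. The local fundamental groups of $X-\cG$ form a complex of groups, with fundamental group $\pi_1(X-\cG)$. We examine the links of its local developments.

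Outside $\cG$, the link is the suspension of a circle of length $2\pi$ or $4\pi$. At an interior point of an edge, it is the suspension of a line. At a vertex, the link in $X$ is tiled by convex spherical triangles, whose corners are the directions of the edges. So its completed universal cover, after removing these corners, is a tree of convex triangles glued along sides.

All these links are CAT(1). By Haefliger's theorem~\cite[III.$\mathcal C$.4.17]{BH}, a nonpositively curved complex of groups with finitely many shapes is developable, with CAT(0) simply connected development. This development is $Z$.

At each of its points, $F$ defines a closed geodesic of length $2\pi$ in the link. A tree of convex triangles has no closed geodesic. Indeed, such a curve would lie in a finite subtree, and by convexity it could enter a terminal triangle only along its glued side; we conclude by removing terminal triangles one at a time. In the suspension of a line, a closed geodesic passes through both poles. This proves the last assertions.
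\end{proof}

\subsection*{Upright roses and inputs}

When all the edges have coordinate directions, $Z$ is a CAT(0) cube complex with rectangular cells. Its \emph{hyperplanes} are the components of the regular levels $x_a=\text{const}$. They are convex and separating, and two hyperplanes of the same direction are disjoint or equal~\cite{Sageev}.

Two segments of direction $a$ that join the same two hyperplanes bound a flat rectangle $\gamma\times I$. Here $\gamma$ is a geodesic in one of the hyperplanes, and $I$ is an interval of values of $x_a$. Coordinates in this subsection are those of $T$.

\begin{lemma}\label{lem-fence}
Assume that the two segments meet no edge of $\widetilde\cG$ of a direction other than $a$. Consider a rod of direction $b\ne a$ whose lifts belong to $\cG$, and whose tube has its range of $x_a$ inside $I$. Then $\gamma$ does not cross the range of this tube in the third coordinate.
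\end{lemma}

\begin{proof}
Otherwise a subrectangle runs across one component of the preimage of the tube, and so meets its central line. By lemma~\ref{lem-cat}, the rectangle contains this line until it reaches its sides. This contradicts the assumption.
\end{proof}

Let $P$ be a component of one of our pieces. Let $P_0$ be obtained by filling in the tilted petals, while keeping their stems removed. Thus $P_0$ is the exterior of a graph $\cG_0$ made of the upright roses, the roses of the inputs, and some circles. It contains no singular circle. Let $Z_0$ be the associated cube complex.

A point of an edge of a rose is \emph{deep} if each of the two parts of the edge that it bounds projects over some interval of $J$ of length $1/8$. Every edge has deep points. We write $h(p)$ for the hyperplane orthogonal to the edge at $p$.

\begin{lemma}\label{lem-pingpong}
Let $\widetilde R\subset Z_0$ be a component of the preimage of a rose $R$. Then $\widetilde R$ is a tree, and $h(p)\cap\widetilde R=\{p\}$ for every deep point $p$. The boundary surface around $R$ is $\pi_1$-injective in $P_0$.
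\end{lemma}

\begin{proof}
Let $p,p'$ be deep points on two distinct edges issuing from a vertex $o$. We show that $h(p)$ and $h(p')$ are disjoint.

If the edges have the same direction, they make an angle at least $\pi$. So $[p,o]\cup[o,p']$ is a geodesic, and it cannot cross a hyperplane twice.

Suppose that the directions differ and that the hyperplanes meet. Then every hyperplane crossing $[o,p]$ meets every hyperplane crossing $[o,p']$. Hence these two segments span a flat rectangle. It projects over a square of side $1/8$ in $J\times J$, which contains the cross-section of the tube of a rod. So a lift of this rod crosses the rectangle transversally, contradicting lemma~\ref{lem-cat}.

Along a reduced edge path, the hyperplanes at deep points therefore bound nested half-spaces. This proves the first two claims.

The fundamental group of the boundary surface is that of the graph of local groups over $R$. The local groups inject, and the development $\widetilde R$ is a tree. This gives the last claim.
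\end{proof}

\begin{lemma}\label{lem-malnormal}
Let $\widetilde R\ne\widetilde R'$ be components of preimages of roses in $Z_0$, with $R$ the rose of an input. Then their stabilizers intersect trivially.
\end{lemma}

\begin{proof}
Let $\alpha\ne1$ preserve both. Its fixed set is convex and contained in $\widetilde\cG_0$, so it cannot meet both trees. By lemma~\ref{lem-pingpong}, an element with an axis in one of the trees has unbounded orbits in $Z_0$. So $\alpha$ has an axis in each tree, and these axes stay at bounded distance. A hyperplane at a deep point of the first axis separates its two ends, and the axis goes arbitrarily far from it on both sides. Hence the second axis crosses this hyperplane too.

Let $e$ be an edge of the first axis, of direction $a$. Take $I=[\frac12,\frac58]$ or $I=[-\frac58,-\frac12]$, on the side of $0$ in $J$ that does not contain the coordinate $x_a$ of the vertex of $R'$. All points over $I$ of the edges of direction $a$ of $R$ and $R'$ are deep. Let $h_1,h_2$ be the hyperplanes crossing $e$ at the ends of $I$, moved slightly if necessary to be regular levels.

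The tree $\widetilde R'$ crosses $h_1$ along an edge $e'$, which continues to a hyperplane $h_2'$ at the level of $h_2$. If $h_2'\ne h_2$, then $\widetilde R'$ can only reach $h_2$ beyond $h_2'$. So $h_2'$ separates $h_1$ from $h_2$ and crosses $e$ over $I$, which is absurd. Thus $e$ and $e'$ bound a rectangle $\gamma\times I$.

The path $\gamma$ starts over $p^*$. By lemma~\ref{lem-fence} and the density of the rods, it stays over the embedded rectangle
\begin{equation}
0.94\le x_{a+1}\le3.06,\qquad0.79\le x_{a+2}\le3.21 .
\end{equation}
At levels in $I$, this region meets no wall $S_b$. So $\gamma$ stays in the collar sheets.

Inner stems of direction $a$ have $|x_{a+1}|<0.93$. By lemma~\ref{lem-upright}, the only edges of direction $a$ that $\gamma$ can meet therefore belong to inputs, and lie over $p^*$. The first straight part of $\gamma$ then projects to a nontrivial segment from $p^*$ to $p^*$ inside an embedded rectangle. This is impossible.
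\end{proof}

\subsection*{Tilted roses}

\begin{lemma}\label{lem-tiltedinc}
For large $q$, the boundary surface around a tilted rose $R$ is $\pi_1$-injective in $P$.
\end{lemma}

\begin{proof}
We use the notation of lemma~\ref{lem-tilted}. Let $\cG_1$ be the union of the lifts of the horizontal rods, and $Z_1$ the associated cube complex. Let $\widetilde R$ be a component of the preimage of $R$. Call \emph{barriers} the horizontal hyperplanes at a fixed regular level close to $t=0$. They are simply connected surfaces. All the edges of $\widetilde R$ are transverse to them, and each edge crosses at least one.

We claim that distinct edges issuing from a vertex $o$ first meet distinct barriers. An edge going up and an edge going down are separated by the level of $o$. So consider two edges going up, the other case being identical.

They leave the lengthened slab containing $o$ through the same hyperplane $h_1$, at points $p$ and $p'$. From there to the first barrier, each edge is vertical, or lies in a nonsingular product region where $x$ and $y$ are outside the core. If they met the same barrier, the vertical segments from $p$ and $p'$ would do so too, and would bound a rectangle $[p,p']\times I$.

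The three directions of $R$ have slopes $|dx/dt|$ equal to $0$, $q/2\nu$ and $q'/\nu$. The vertex lies at a height at least $\nu L/4$ from $h_1$. So if the two edges have different directions, the developed values of $x$ at $p$ and $p'$ differ by more than $2L$, for large $q$.

If they have the same direction, they make an angle $2\pi$ around the stem. Then $[p,p']$ passes through the stem, where $x$ again differs from its value at $p$ by more than $2L$. In both cases $[p,p']$ crosses all values of $x$, which contradicts lemma~\ref{lem-fence}. The claim follows.

Consequently, the map from $\widetilde R$ to the tree dual to the barriers is locally injective, hence injective. So $\widetilde R$ is a tree and meets each barrier at most once.

Cut $Z_1-\widetilde R$ along the barriers that meet $\widetilde R$. Each is a once-punctured plane, whose fundamental group is generated by a meridian. The proof of lemma~\ref{lem-cat} applies to $\widetilde R\subset Z_1$, and shows that the local groups inject in $\pi_1(Z_1-\widetilde R)$. This group is therefore a tree of groups amalgamated along the meridians.

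The surface around $\widetilde R$ is a tree of punctured spheres amalgamated along the same meridians. By the normal form theorem, it is $\pi_1$-injective in $Z_1-\widetilde R$. Finally, a loop on the surface around $R$ that is null-homotopic in $P$ lifts to a loop on this surface that is null-homotopic in $Z_1-\widetilde R$. It is therefore trivial.
\end{proof}

\subsection*{Conclusion}

\begin{proposition}\label{prop-piece}
The manifold $P$ is aspherical, its boundary is $\pi_1$-injective, and $\pi_1(P)$ contains no $\Z^2$.

Consider two distinct boundary components of its universal cover. If one comes from an input and the other does not come from a tilted output, then their stabilizers intersect trivially.
\end{proposition}

\begin{proof}
Lemmas~\ref{lem-pingpong} and~\ref{lem-tiltedinc} show that the boundary is $\pi_1$-injective. Let $Z$ be the space associated to the union $\cG$ of all the roses, tilted petals included. The components of $\widetilde\cG$ are then trees. So $Z$ is obtained from the universal cover of $P$ by attaching mapping cylinders of maps from planes to trees. Since $Z$ is contractible, $P$ is aspherical.

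Suppose that $\pi_1(P)$ contains $\Z^2$. By~\cite{Bridson}, the cellular isometries of a polyhedral complex with finitely many shapes are semisimple, and their translation lengths form a discrete set. The splitting of minimal sets~\cite[II.6.8, II.6.9]{BH} then shows that either a nontrivial element of $\Z^2$ has a fixed point, or $Z$ contains a flat plane.

In the first case, the fixed set is a convex subset of $\widetilde\cG$. So $\Z^2$ preserves a component of $\widetilde\cG$, and lies in the group of a boundary surface. This is impossible, as these surfaces have genus at least three.

In the second case the plane avoids $\widetilde\cG$, by lemma~\ref{lem-cat}, because every edge ends at a vertex. It is therefore straight, and transverse to some direction $a$. Its projection to the torus of the two other coordinates is a covering. Over the cross-section of the tube of a rod, the plane must then meet a lift of that rod, a contradiction.

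For the last assertion, let $\alpha$ stabilize both components. Their stabilizers inject in $\pi_1(P_0)$. If the two components have distinct images in the universal cover of $P_0$, lemma~\ref{lem-malnormal} gives $\alpha=1$.

Otherwise the second is the translate of the first by some $g\ne1$ in the kernel of $\pi_1(P)\to\pi_1(P_0)$. Then $\alpha$ and $g^{-1}\alpha g$ both stabilize the first component and have the same image, so they are equal. If $\alpha\ne1$, its image has infinite order, and $\alpha$ and $g$ generate a group $\Z^2$. Hence $\alpha=1$.
\end{proof}

\begin{theorem}\label{thm-main}
\thmmain
\end{theorem}

\begin{proof}
Let $M$ be a component of the manifold given by corollary~\ref{cor-glue}. By proposition~\ref{prop-piece}, it is a graph of aspherical spaces glued along $\pi_1$-injective aspherical surfaces. So $M$ is aspherical.

Suppose that $\pi_1(M)$ contains $\Z^2$. By the same proposition, this subgroup fixes no vertex of the Bass--Serre tree. So it preserves a line, and some $\alpha\ne1$ fixes this line pointwise.

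Each edge of the tree is an output at one end and an input at the other. Take an edge of the line, and look at the end where it is an input. By proposition~\ref{prop-piece}, the next edge of the line must be a tilted output. At its other end, this next edge is an input of a piece of small type, and that piece has no tilted output. Proposition~\ref{prop-piece} then gives $\alpha=1$, a contradiction.

Replace $M$ by its orientation cover if necessary. By geometrization~\cite{BBBMP}, a closed orientable aspherical $3$-manifold whose fundamental group contains no $\Z^2$ is hyperbolic.
\end{proof}

\begin{corollary}\label{cor-conf}
\corconf
\end{corollary}

\begin{proof}
The form $Q$ in the charts of $M$ is well defined up to a positive factor. A partition of unity gives a metric in this conformal class.
\end{proof}

\paragraph{Note}
The holonomy of each gluing surface consists of translations. So the kernel of the holonomy of $M$ contains a nonabelian free group. In particular, the developing map is not a covering of $\R^3$, nor of the complement of an affine subspace. The alternative found in~\cite{Fried} and~\cite{Alexandre} thus fails for Lorentzian similarities.

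\paragraph{Open question}
The construction gives no control on the commensurability class of $M$. Does every closed hyperbolic $3$-manifold have a finite cover with a conformally flat Lorentzian metric?

\end{document}
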